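\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Ginzburg--Landau flow and a mean-field law with line tension]{On the convergence of the Ginzburg--Landau heat flow to a mean-field law with line tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the parabolic Ginzburg--Landau equation on the torus of any dimension, with energies up to order $|\log\e|^2$. In this range the total length or area of the vortices may diverge. For arbitrary initial data and all times, the energy splits in the limit into a kinetic part and a varifold of codimension two, which together satisfy a Brakke-type inequality. For well-prepared data in dimensions $n\ge3$, we prove convergence to a mean-field law in which vortices move by their curvature plus a nonlocal force, as long as this law has a classical solution. The proof adapts Le's treatment of the Ohta--Kawasaki equation by Gamma-convergence of gradient flows. Its main new tool is a positivity property of the stress-energy tensor on sets of small fractional capacity. We also prove the conjecture of Baldo, Jerrard, Orlandi and Soner that the Gamma-limit of the energy in dimensions $n\geq 4$ is given by the mass norm of the vorticity.
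\end{abstract}
\maketitle

\section{Introduction}

\subsection{The parabolic Ginzburg--Landau equation}
We consider, as $\e\to0$, the complex-valued solutions of
\begin{equation}\label{GL}
\partial_tu_\e=\Delta u_\e+\e^{-2}u_\e(1-|u_\e|^2)\quad\text{in }(0,\infty)\times\T^n,\qquad u_\e(0)=u_\e^0\in H^1\cap L^\infty,
\end{equation}
where $\T^n=\R^n/\mathbb Z^n$. This is the $L^2$ gradient flow of
\[
E_\e(u_\e)=\int e_\e\,dx,\qquad e_\e=\tfrac12|\nabla u_\e|^2+W_\e,\qquad W_\e=\frac{(1-|u_\e|^2)^2}{4\e^2}.
\]
A vortex has codimension two and costs about $\pi L$ per unit $(n-2)$-area, where $L=|\log\e|$. We allow a total vortex area of order $N=N_\e\ge1$. Throughout, we assume
\begin{equation}\label{regime}
E_\e(u_\e^0)\le Mg,\qquad g:=NL,\qquad \sqrt{N/L}\to\lambda\in[0,\infty).
\end{equation}
The case $\lambda>0$, in which $g\sim|\log\e|^2$, is the critical one. There the self-energy of the vortices and their interaction energy have the same order.

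Let $\la\cdot,\cdot\ra$ be the real inner product of $\C$ or $\C^{n+1}$. We identify $1$-forms with vector fields and $2$-forms with antisymmetric matrices, so that $(dv)_{kl}=\partial_kv_l-\partial_lv_k$. The divergence of a matrix is taken row by row. With $j(u)=\la iu,\nabla u\ra$, the normalized current and vorticity are
\[
v_\e=\frac{j(u_\e)}{\sqrt g},\qquad \omega_\e=\frac{dj(u_\e)}{N}.
\]
The stress-energy tensors of $u_\e$ and of a vector field $v$ are
\[
S_\e=e_\e I-Q_\e,\quad (Q_\e)_{kl}=\la\partial_ku_\e,\partial_lu_\e\ra,\qquad S[v]=\tfrac12|v|^2I-v\otimes v.
\]

\subsection{The mean-field law with line tension}
In a suitable orthonormal basis, a $2$-form reads $\omega=\sum_i\omega_i\,dx_{2i-1}\wedge dx_{2i}$. Its \emph{mass norm} is $|\omega|=\sum_i|\omega_i|=\frac12\tr(\omega^T\omega)^{1/2}$. The limiting energy is
\begin{equation}\label{limE}
E(v,\omega)=\frac12\int|\omega|+\frac12\int|v|^2dx,\qquad dv=\lambda\omega .
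\end{equation}
The first term is a short-range tension. When $\lambda>0$, the second contains the long-range Biot--Savart interaction.

Suppose that $\omega$ is exact and has rank two at every point, and set $\xi=\omega/|\omega|$. The kernel of $\omega$ is tangent to a foliation of codimension two. Its leaves are the vortices, and we write $H$ for their mean curvature vector. The limiting law is
\begin{equation}\label{MF}
\left\{\begin{aligned}
&\partial_t\omega=d(\omega V),\qquad V=H+2\lambda\,\xi v,\\
&\partial_tv=\nabla\dv v+\lambda\,\omega V,\qquad dv=\lambda\omega .
\end{aligned}\right.
\end{equation}
The first equation says that $\omega$ is transported by $V$. For $n=3$ and $\lambda=1$ the system becomes
\[
\partial_tv=\nabla\dv v+\big((\tau\cdot\nabla)\tau+2v\times\tau\big)\times\operatorname{curl}v,\qquad \tau=\frac{\operatorname{curl}v}{|\operatorname{curl}v|}.
\]
By a \emph{classical solution} we mean a solution $(v,\omega)\in C^3([0,T_*]\times\T^n)$ with $\omega$ exact and of rank two everywhere. One exists for a short time for all smooth data of this type (Proposition \ref{exist}). For $n=3$ the rank condition only says that $\omega$ does not vanish. It holds for $\omega=d\alpha$ whenever $\alpha$ is $C^1$-close to $(\sin2\pi x_3,\cos2\pi x_3,0)$. Pulling back by submersions $\T^n\to\T^3$ gives examples for $n>3$.

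\subsection{Related and previous results}
For bounded $N$ and $n\geq3$, the vortices of \eqref{GL} move by mean curvature. This was shown for smooth flows in \cite{JS99,Lin}, and in Brakke's sense under a density assumption by Ambrosio and Soner \cite{AS}. Bethuel, Orlandi and Smets \cite{BOS} proved it for all data of energy $O(|\log\e|)$.

For $N\to\infty$, the results on \eqref{GL} that we know of are two-dimensional. Kurzke and Spirn \cite{KS} treated very slowly growing $N$. Serfaty \cite{Ser} covered $1\ll N\lesssim|\log\e|$ for well-prepared data and a regular limit with nonnegative vorticity. Her equation in the critical regime is \eqref{MF} with $n=2$ and $H=0$. Pinning and forcing were added in \cite{DS}, and planar critical points with many vortices were studied in \cite{SS03}. In three dimensions, a mean-field model with magnetic field was derived formally by Chapman \cite{Ch}; see \cite{RS} for its ill-posedness and its regularization. We know of no rigorous derivation of a law of this kind from \eqref{GL} for $n\geq3$.

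On the static side, Baldo, Jerrard, Orlandi and Soner \cite{BJOS} proved for $n=3$ that $E_\e/g$ Gamma-converges to \eqref{limE}. For $n\ge4$ they obtained a lower bound with the smaller comass norm. They left both the sharp lower bound and the upper bound open, and conjectured that the mass norm is the right one.

Our starting point is that \eqref{limE} is a codimension two analogue of the nonlocal area functional of Ohta and Kawasaki. For that model, Le \cite{Le} passed to the limit in the gradient flow by the scheme of Sandier and Serfaty \cite{SS04}. He observed that only the short-range part of the energy can carry extra multiplicity, and that this can destroy the lower bound on the slope, since curvature may then cancel the nonlocal force. His remedy has two steps. First, the bound on the dissipation shows that the short-range part is a varifold at almost every time. Second, the decay of energy from well-prepared data shows that this varifold has no extra multiplicity. We carry out both steps for \eqref{GL}.

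\subsection{Main results}
We call $(\mu,T)$ an \emph{$(n-2)$-varifold} if $\mu$ is a finite nonnegative measure and $T$ is a measurable field of symmetric matrices with
\[
0\le T\le I,\qquad \tr T=n-2\qquad\mu\text{-a.e.}
\]
Such matrices are exactly the averages of orthogonal projections onto $(n-2)$-planes. Thus $\mu$ is the weight of a general $(n-2)$-varifold in the usual sense, with first variation $-\dv(T\mu)$. No rectifiability is implied.

Our first theorem requires nothing of the data beyond \eqref{regime}.

\begin{theorem}\label{global}
Let $n\ge2$ and let $u_\e$ satisfy \eqref{GL} and \eqref{regime}. Along a subsequence, $(v_\e(t),\omega_\e(t))$ converges in distributions for every $t\ge0$ to a pair $(v(t),\omega(t))$ which is weakly continuous in $t$. There are $(n-2)$-varifolds $(\mu_t,T_t)$ and, with $\mu=\mu_t\,dt$, vector fields $U,Z\in L^2(\mu)$ such that the following hold on $(0,\infty)\times\T^n$.

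\noindent (i) In the sense of Radon measures,
\[
\frac{W_\e}g\wto0,\qquad\frac{e_\e}g\wto\frac{|v|^2}2+\mu,\qquad \frac{S_\e}g\wto S[v]+T\mu,\qquad\text{and}\quad|\omega|\le2\mu .
\]
(ii) We have $\dv v\in L^2$, $dv=\lambda\omega$, $\partial_t\omega=2d(Z\mu)$, $\partial_tv=\nabla\dv v+2\lambda Z\mu$, and
\begin{equation}\label{force}
U\mu=\dv(T\mu)+\dv S[v]+v\dv v .
\end{equation}
(iii) In the sense of distributions,
\begin{equation}\label{brakke}
\partial_t\Big(\frac{|v|^2}2+\mu\Big)+\dv\big(U\mu-v\dv v\big)\le-(\dv v)^2-\max\{|U|^2,|Z|^2\}\,\mu .
\end{equation}
\end{theorem}

\begin{remark}
For smooth $v$, the last two terms of \eqref{force} add up to $\lambda\omega v$. If $\lambda=0$, then $v$ is closed and solves the heat equation, and it drops out of \eqref{force} and \eqref{brakke}. In that case $U$ is the generalized mean curvature of the varifold, and \eqref{brakke} gives Brakke's inequality. This part of \cite{BOS} therefore persists, on the torus, for all energies $o(|\log\e|^2)$. The rectifiability proved there does not persist, as the next theorem shows.
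\end{remark}

\begin{theorem}\label{classical}
Let $n\ge3$ and $N\to\infty$. Let $(\bar v,\bar\omega)$ be a classical solution of \eqref{MF} on $[0,T_*]$, with velocity $V$. Assume that at $t=0$
\begin{equation}\label{prepared}
(v_\e(t),\omega_\e(t))\to(\bar v(t),\bar\omega(t))\ \text{ in distributions},\qquad \frac{E_\e(u_\e(t))}g\to E(\bar v(t),\bar\omega(t)).
\end{equation}
Then \eqref{prepared} holds for every $t\in[0,T_*]$, and $\mu=\frac12|\bar\omega|\,dx\,dt$ on $(0,T_*)\times\T^n$. Moreover, we have the transport estimate
\begin{equation}\label{transport}
\frac1g\int_0^{T_*}\!\!\int_{\T^n}\Big|\partial_tu_\e+V\cdot\nabla u_\e-i\sqrt g\,u_\e\,(\dv\bar v+V\cdot\bar v)\Big|^2dx\,dt\to0 .
\end{equation}
\end{theorem}

No regularity is assumed of the limit of $u_\e$ itself. Both theorems rest on a static result, which also applies to critical points.

\begin{theorem}\label{static}
Let $n\ge2$ and let $g$ be as in \eqref{regime}. Let $u_\e\in C^\infty(\T^n;\C)$ satisfy $|u_\e|\le2$ and
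\begin{equation}\label{slope}
E_\e(u_\e)+\int|f_\e|^2dx\le Cg,\qquad f_\e:=\Delta u_\e+\e^{-2}u_\e(1-|u_\e|^2).
\end{equation}
Then $W_\e/g\to0$ in $L^1$. Along a subsequence, $v_\e\wto v$ in $L^2$, and there is an $(n-2)$-varifold $(\mu,T)$ with $e_\e/g\wto\frac12|v|^2+\mu$ and $S_\e/g\wto S[v]+T\mu$.
\end{theorem}

Our last theorem proves the conjecture of \cite{BJOS}, whose Jacobian $J$ is our $\omega/2$. It also provides well-prepared data for every classical solution.

\begin{theorem}\label{gamma}
Let $n\geq2$, and let $O$ be $\T^n$ or a bounded Lipschitz domain of $\R^n$, all energies being taken over $O$. Let $N\to\infty$ and $\sqrt{N/L}\to\lambda\in[0,\infty)$.

\noindent (i) If $E_\e(u_\e)\le Cg$ and $(v_\e,\omega_\e)\to(v,\omega)$ in distributions, then $\liminf E_\e(u_\e)/g\ge E(v,\omega)$.

\noindent (ii) Let $v\in L^2$, let $\omega=d\alpha$ with $\alpha$ and $\omega$ finite measures, and let $dv=\lambda\omega$. Then there are Lipschitz maps $u_\e$ with $(v_\e,\omega_\e)\to(v,\omega)$ in distributions and $E_\e(u_\e)/g\to E(v,\omega)$.
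\end{theorem}

The corresponding compactness statement is proved in all dimensions in \cite{BJOS}.

\subsection{Ideas of the proofs}
\textbf{1.} In \cite{Le} the varifold is supplied by a theorem of Tonegawa. In \cite{AS,BOS} it comes from a lower bound on the $(n-2)$-density of $\mu$. Here $\mu$ may be absolutely continuous, so the codimension two structure must be detected before passing to the limit. We show that the energy converges strongly outside a set of small $H^{1-\beta}$-capacity. On that set, we test the stress-energy identity with a vector field built from a truncated Bessel potential. This is an averaged form of the monotonicity formula, and it shows that the stress there is nonnegative up to $O(\beta)$. We use the pointwise inequality of \cite{CC} and an estimate in the style of Hedberg \cite{Hed}.

\textbf{2.} The multiplicity in \cite{Le} is an odd integer, so a small energy excess forces it to be one. A diffuse vorticity has no such gap. We replace it by a Gronwall inequality for the excess $\mu-\frac14\xi:\omega$ plus the squared $L^2$ error in $v$. The first quantity is of the type introduced by Jerrard and Smets \cite{JSm}; see also \cite{BD,FLS,HL}. The second corresponds to the modulated energy of \cite{Ser}. Energy lower bounds control the stress normal to the vortices only by the \emph{square root} of the excess. The inequality $T\ge0$ makes this control linear.

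\textbf{3.} The lower bound in Theorem \ref{gamma} follows quickly from the product estimate of \cite{SSprod}. For the upper bound we take the vortices to be the zeros of a Gaussian random field made of wave packets. This is suggested by the equidistribution of zeros of random holomorphic sections \cite{SZ}.

\smallskip
Section \ref{sec:grad} describes the two gradient flows, and Section \ref{sec:key} collects the lower bounds that we use. Theorems \ref{static}, \ref{global}, \ref{classical} and \ref{gamma} are proved in Sections \ref{sec:stress}, \ref{sec:global}, \ref{sec:classical} and \ref{sec:gamma} respectively.

\emph{Notation.} Constants $C$ do not depend on $\e$. For matrices we write $A:B=\sum A_{kl}B_{kl}$ and $A(X,Y)=X\cdot AY$.

\section{The two equations as gradient flows}\label{sec:grad}

\subsection{The Ginzburg--Landau flow}
For any smooth $u_\e$, with $f_\e$ as in \eqref{slope},
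\begin{equation}\label{ident}
\dv S_\e=-\la f_\e,\nabla u_\e\ra,\qquad \dv j(u_\e)=\la iu_\e,f_\e\ra .
\end{equation}
Solutions of \eqref{GL} are smooth for $t>0$. They satisfy $f_\e=\partial_tu_\e$ and
\begin{equation}\label{energy}
\partial_te_\e=-|\partial_tu_\e|^2+\dv\la\partial_tu_\e,\nabla u_\e\ra,\qquad E_\e(u_\e(t))+\int_0^t\!\!\int|\partial_tu_\e|^2=E_\e(u_\e^0).
\end{equation}
The function $\rho=|u_\e|^2$ satisfies $\partial_t\rho\le\Delta\rho+2\e^{-2}\rho(1-\rho)$. By comparison,
\begin{equation}\label{sup}
|u_\e(t)|^2\le1+\e^2/(2t).
\end{equation}

\subsection{The gradient flow of the limiting energy}\label{frames}
Let $\omega=|\omega|\xi$ be closed and of rank two. At a given point, choose orthonormal coordinates in which $\xi=dx_1\wedge dx_2$. We call them \emph{adapted}, and we reserve $m,m'$ for indices in $\{3,\dots,n\}$. Since $\xi$ takes values in the unit simple $2$-forms, all first derivatives of $\xi_{12}$ and $\xi_{mm'}$ vanish at the point. Hence, at that point,
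\begin{equation}\label{divxi}
(\dv\xi)_k=\sum_m\partial_m\xi_{km}\quad(k=1,2),\qquad(\dv\xi)_m=-\partial_1\xi_{1m}-\partial_2\xi_{2m}.
\end{equation}
A field normal to the leaves has the form $V=\xi b$, and then
\begin{equation}\label{normal}
V_1=b_2,\quad V_2=-b_1,\quad V_m=0,\qquad\partial_kV_m=V_2\partial_k\xi_{1m}-V_1\partial_k\xi_{2m}.
\end{equation}
It follows that
\begin{equation}\label{tangdiv}
\sum_m\partial_mV_m=-V\cdot\xi\dv\xi,\qquad\text{that is,}\qquad H=\xi\dv\xi .
\end{equation}
Along a deformation $\partial_t\omega=d(\omega V)$, $\partial_tv=\nabla p+\lambda\omega V$ with $V$ normal, integration by parts now gives
\[
\frac d{dt}E(v,\omega)=-\int p\dv v-\frac12\int|\omega|\,V\cdot(H+2\lambda\xi v).
\]
Thus \eqref{MF} is the gradient flow of $E$ for the metric $\int p^2+\frac12\int|\omega||V|^2$.

\subsection{Short-time existence}
The next result is used only to show that classical solutions exist.

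\begin{propo}\label{exist}
Let $v_0,\omega_0$ be smooth, with $\omega_0$ exact and of rank two everywhere, and $dv_0=\lambda\omega_0$. Then \eqref{MF} has a classical solution with these data on some interval $[0,T_*]$.
\end{propo}

\begin{proof}
Let $P(x)$ be the orthogonal projection onto $\ker\omega_0(x)$. Set $D_k=\sum_lP_{kl}\partial_l$ and $\mathcal L=\sum_kD_kD_k$. Since $\omega_0$ is closed, the brackets $[D_k,D_l]$ are smooth combinations of the $D_k$. For an integer $s$ and $T_*\le1$, put
\[
\|Y\|_{\mathcal X_s}=\|(Y,DY)\|_{L^\infty(0,T_*;H^s)}+\|(\partial_tY,DDY)\|_{L^2(0,T_*;H^s)}.
\]
We claim that $\partial_tY-\mathcal LY=h$, $Y(0)=0$ has a unique solution, with
\begin{equation}\label{linear}
\|Y\|_{\mathcal X_s}\le C_s\|h\|_{L^2H^s}.
\end{equation}
Let $\mathcal L_0=-\sum D_k^*D_k$ and let $y$ be a spatial derivative of $Y$ of order at most $s$. Commuting derivatives,
\[
\|\partial_ty\|_2^2+\|\mathcal L_0y\|_2^2+\frac d{dt}\|Dy\|_2^2=\|\partial_ty-\mathcal L_0y\|_2^2\le C\|(h,Y,DY)\|_{H^s}^2 .
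\]
Two integrations by parts and the bracket property give $\|DDy\|_2\le C(\|\mathcal L_0y\|_2+\|Dy\|_2)$. Gronwall's lemma yields \eqref{linear}. For existence, add the fields $\delta\partial_k$ to the family $(D_k)$. The equation becomes uniformly parabolic, the estimate is uniform in $\delta\le1$, and we let $\delta\to0$.

Fix $s$ large. Given $Y$ with $Y(0)=0$ and $\|Y\|_{\mathcal X_s}\le\eta\ll1$, let $X=\mathrm{id}+Y$, $\omega=X_*\omega_0$ and $\tilde V=\partial_tX\circ X^{-1}$. Then $\partial_t\omega=d(\omega\tilde V)$. Define $v$ by
\[
\partial_tv-\Delta v=\lambda(\omega\tilde V+\dv\omega),\qquad v(0)=v_0 .
\]
The form $dv-\lambda\omega$ solves the heat equation with zero data. Therefore $dv=\lambda\omega$ and $\partial_tv=\nabla\dv v+\lambda\omega\tilde V$. As $\omega$ is bounded in $L^\infty H^{s-1}$ and $\tilde V$ in $L^2H^s$, the usual heat estimates give $\|v\|_{L^2H^s}\le C\sqrt{T_*}$.

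Let $(a^{kl})$ be the inverse on $\ker\omega_0$ of the matrix $(D_kX\cdot D_lX)$, extended by zero. Both $a$ and $\xi\circ X$ are smooth functions of $(x,DY)$, and $a=P$ when $DY=0$. The normal part of $\sum a^{kl}D_kD_lX$ is $H\circ X$. Define $\hat Y$ by $\hat Y(0)=0$ and
\[
\partial_t\hat Y-\mathcal L\hat Y=\sum(a^{kl}-P_{kl})D_kD_lY+\sum a^{kl}D_kD_l\,\mathrm{id}+2\lambda(\xi v)\circ X .
\]
By \eqref{linear}, $\|\hat Y\|_{\mathcal X_s}\le C(\eta^2+\sqrt{T_*})$. Composition and inversion are Lipschitz in $H^{s-1}$ on the bounded subsets of $H^s$ considered here. So the same estimates, with one derivative less, show that $Y\mapsto\hat Y$ has Lipschitz constant $C(\eta+\sqrt{T_*})$ in $\mathcal X_{s-1}$. For small $\eta$ and then small $T_*$, there is a fixed point. For it, $\tilde V-H-2\lambda\xi v\in\ker\omega$, so \eqref{MF} holds. For large $s$ the equations give $C^3$ regularity in space and time.
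\end{proof}

\section{Gamma-convergence of gradient flows and key inequalities}\label{sec:key}

The scheme of \cite{SS04} needs sharp lower bounds for the energy, the velocity and the slope. We will read all three from one matrix of defect measures. We use two known results.

The first is the Jacobian estimate of Jerrard and Soner \cite[Theorem 2.1]{JS02}, integrated over coordinate planes. There are $\alpha_0,C>0$ such that, for $\e<1/2$, $u\in H^1(\T^n;\C)$ and $\phi\in C^1(\T^n)$,
\begin{equation}\label{jac}
\Big|\int\phi\,dj(u)\Big|\le C\frac{E_\e(u)}L\|\phi\|_\infty+C\e^{\alpha_0}(1+E_\e(u))\|\phi\|_{C^1}.
\end{equation}

The second is the product estimate of Sandier and Serfaty \cite[Theorem 1]{SSprod}. Let $O\subset\R^d$ be open, and let $u_\e$ have Ginzburg--Landau energy $O(g)$ on compact subsets, with $g$ as in \eqref{regime}. Then, along a subsequence, $dj(u_\e)/N$ converges in distributions to a measure $\Omega$, and for all $X,Y\in C_c(O;\R^d)$,
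\begin{equation}\label{prod}
\frac12\Big|\int\Omega(X,Y)\Big|\le\liminf_{\e\to0}\frac1g\|X\cdot\nabla u_\e\|_2\|Y\cdot\nabla u_\e\|_2 .
\end{equation}

\begin{lemma}\label{defect}
In this setting, along a further subsequence, $j(u_\e)/\sqrt g\wto v$ in $L^{4/3}_{\rm loc}$ with $v\in L^2_{\rm loc}$, and $Q_\e/g\wto v\otimes v+R$ as measures. The Hermitian matrix of measures $R+\frac i2\Omega$ is nonnegative. In particular $R\ge0$ and $|\Omega|\le\tr R$.
\end{lemma}

\begin{proof}
The fields $j(u_\e)/(|u_\e|\sqrt g)$ are bounded in $L^2_{\rm loc}$, and $|u_\e|\to1$ in $L^4_{\rm loc}$. This gives the first assertion.

For $q\in\R^d$, the map $u_\e e^{-i\sqrt g\,q\cdot x}$ has energy $O(g)$ and current $j(u_\e)-\sqrt g|u_\e|^2q$. Its limiting vorticity is again $\Omega$, because $\sqrt g(1-|u_\e|^2)\to0$ in $L^2_{\rm loc}$. Apply \eqref{prod} to it with the fields $\phi X,\phi Y$, where $X,Y$ are constant and $\phi$ is any cutoff. We obtain, as measures,
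\[
|\Omega(X,Y)|\le R(X,X)+R(Y,Y)+(|X|^2+|Y|^2)|v-q|^2dx .
\]
Take densities with respect to $dx+|R|+|\Omega|$. Almost everywhere, the inequality holds for all rational $X,Y,q$, hence for all $X,Y,q$. Choosing $q=v(x)$ gives $|\Omega(X,Y)|\le R(X,X)+R(Y,Y)$. This is the asserted nonnegativity. Summing it over the mutually orthogonal planes in the normal form of $\Omega$ gives $|\Omega|\le\tr R$.
\end{proof}

The lemma bounds $R$ from below. The bound on the slope also needs the upper bound $R\le\frac12(\tr R)I$ in the space variables. This is the subject of the next section.

\section{An inequality for the stress-energy tensor}\label{sec:stress}

In this section $u_\e$ satisfies the assumptions of Theorem \ref{static}, and $v_\e\wto v$ in $L^2$.

\begin{lemma}[Main Lemma]\label{main}
For every nonnegative $\varphi\in C^1(\T^n)$ and every $a\in\R^n$ with $|a|\le1$,
\begin{equation}\label{mainineq}
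\liminf_{\e\to0}\frac1g\int\varphi\,\big(S_\e(a,a)-W_\e\big)\,dx\ge\int\varphi\,S[v](a,a)\,dx .
\end{equation}
\end{lemma}

Let $G_s(z)=(4\pi s)^{-n/2}e^{-|z|^2/4s}$. For a periodic function $h$ we write $h_s=G_s*h$. We will use
\begin{equation}\label{gauss}
|\nabla G_s|\le Cs^{-1/2}G_{2s},\qquad G_s\le2^{n/2}G_{s'}\ \ (s\le s'\le2s),\qquad 2sD^2G_s+G_sI\ge0,
\end{equation}
and, for $\gamma>0$,
\begin{equation}\label{bessel}
(1-\Delta)^{-\gamma}h=\frac1{\Gamma(\gamma)}\int_0^\infty s^{\gamma-1}e^{-s}h_s\,ds .
\end{equation}

Set $s_\e=\e^{\alpha_0}$ and
\[
\sigma=\frac{e_\e}g+\big(1+|G_{s_\e}*\omega_\e|_2^2\big)^{1/2},
\]
where $|\cdot|_2$ is the Euclidean norm. This function is smooth and positive. We have $\|G_{s_\e}*\phi\|_{C^1}\le C\e^{-\alpha_0/2}\|\phi\|_\infty$, so \eqref{jac} and duality give $\int\sigma\le C$.

Fix $\beta\in(0,\frac12)$ and $\Lambda\ge1$, and let $\gamma=1-\beta$. Fix a smooth, concave, nondecreasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$ and $\psi=1$ on $[1,\infty)$. Define
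\[
\Phi=(1-\Delta)^{-\gamma}\sigma,\qquad w=\psi(\Phi/\Lambda),\qquad \mathcal G_\e=\{\Phi\le\Lambda\}.
\]
Then $0\le w\le1$, and $w=1$ outside $\mathcal G_\e$. Since $\int\Phi=\int\sigma$,
\begin{equation}\label{wsmall}
\int w\,dx\le C/\Lambda .
\end{equation}
We treat separately the parts of \eqref{mainineq} weighted by $w$ and by $1-w$.

\begin{propo}\label{bad}
With $C$ independent of $\e$, $\beta$ and $\Lambda$,
\[
\frac1g\int\varphi\,w\,\big(S_\e(a,a)-W_\e\big)\,dx\ge-C\big(\beta+\Lambda^{-1/(2n)}\big).
\]
\end{propo}

\begin{proof}
\emph{Step 1: $\nu:=(1-\Delta)^\gamma w$ is nonnegative.} Jensen's inequality, $\psi(0)=0$ and concavity give
\[
e^{-s}w_s\le\psi(e^{-s}\Phi_s/\Lambda)\le w+\Lambda^{-1}\psi'(\Phi/\Lambda)\,(e^{-s}\Phi_s-\Phi).
\]
For $0<\gamma<1$ we have $(1-\Delta)^\gamma h=c_\gamma\int_0^\infty(h-e^{-s}h_s)s^{-1-\gamma}ds$ with $c_\gamma>0$. Hence $\nu\ge\Lambda^{-1}\psi'(\Phi/\Lambda)\sigma\ge0$.

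\emph{Step 2: the test field.} Let $\zeta=(1-\Delta)^{-1}w=(1-\Delta)^{-\gamma-1}\nu\geq0$. By \eqref{bessel} and \eqref{gauss},
\[
B:=2\gamma D^2\zeta+wI=\frac1{\Gamma(\gamma)}\int_0^\infty s^{\gamma-1}e^{-s}\big(2sD^2\nu_s+\nu_sI\big)ds\ge0 .
\]
Its trace is $\tr B=nw+2\gamma(\zeta-w)$. Put
\[
A=a\otimes a-\tfrac12I,\qquad X=-2\gamma A\nabla\zeta,\qquad\text{so that}\qquad\nabla X=A(wI-B).
\]
By elliptic regularity and \eqref{wsmall},
\begin{equation}\label{Xsmall}
\|\zeta\|_\infty+\|X\|_\infty\le C\|w\|_{L^{2n}}\le C\Lambda^{-1/(2n)}.
\end{equation}

\emph{Step 3: a pointwise inequality.} Let $z\in\R^n$ and $z'=z-(a\cdot z)a$. Since $e_\e\ge\frac12Q_\e(a,a)$,
\begin{align*}
S_\e z\cdot Az&=e_\e(a\cdot z)^2-\tfrac12e_\e|z|^2-(a\cdot z)Q_\e(a,z)+\tfrac12Q_\e(z,z)\\
&\ge-\tfrac12e_\e|z|^2+\tfrac12Q_\e(z',z')\ \ge\ -\tfrac12e_\e|z|^2 .
\end{align*}
The matrix $B$ is a sum of matrices $z\otimes z$, so $S_\e:(AB)\ge-\frac12e_\e\tr B$. Moreover $\tr S_\e=(n-2)e_\e+2W_\e$, and hence $S_\e:A=S_\e(a,a)-W_\e-\frac{n-2}2e_\e$. Combining these facts with the formula for $\tr B$,
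\begin{equation}\label{pointwise}
S_\e:\nabla X\le w\big(S_\e(a,a)-W_\e\big)+e_\e(\beta w+\gamma\zeta).
\end{equation}
Finally, \eqref{ident} and \eqref{slope} give
\[
\Big|\int\varphi\,S_\e:\nabla X\Big|=\Big|\int\varphi\la f_\e,X\cdot\nabla u_\e\ra-S_\e(X,\nabla\varphi)\Big|\le Cg\|X\|_\infty .
\]
Multiply \eqref{pointwise} by $\varphi/g$, integrate, and use \eqref{Xsmall}.
\end{proof}

\begin{propo}\label{good}
For fixed $\beta$ and $\Lambda$,
\[
\int_{\mathcal G_\e}\Big(\Big|\frac{Q_\e}g-v\otimes v\Big|+\frac{W_\e}g\Big)dx\to0 .
\]
\end{propo}

\begin{proof}
Here constants may depend on $\beta$ and $\Lambda$. Restricting the integral \eqref{bessel} for $\Phi$ to $[s,2s]$ and using \eqref{gauss}, we find
\begin{equation}\label{morrey}
\sigma_s\le Cs^{\beta-1}\quad\text{on }\mathcal G_\e,\qquad 0<s\le2 .
\end{equation}

\emph{Step 1: the modulus.} Let $\rho=|u_\e|^2$. Then $|\nabla\rho|^2\le Cg\sigma$ and $(1-\rho)^2\le4\e^2g\sigma$. By \eqref{gauss} and Jensen's inequality, $|\partial_s\rho_s|=|\Delta\rho_s|\le Cs^{-1/2}(g\sigma_{2s})^{1/2}$. So on $\mathcal G_\e$,
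\[
|1-\rho|\le|1-\rho_{\e^2}|+\int_0^{\e^2}|\partial_s\rho_s|\,ds\le C\sqrt g\,\e^\beta .
\]
For small $\e$ we thus have $\mathcal G_\e\subset\{|1-\rho|<\delta\}$ with $\delta=\e^{\beta/2}$.

Let $\theta$ be the truncation of $1-\rho$ at the levels $\pm\delta$. Multiplying
\[
\tfrac12\Delta\rho+\e^{-2}\rho(1-\rho)=|\nabla u_\e|^2+\la u_\e,f_\e\ra
\]
by $\theta$ and integrating, we get
\[
\frac12\int_{\{|1-\rho|<\delta\}}|\nabla\rho|^2+\frac1{\e^2}\int\rho(1-\rho)\theta\le C\delta g .
\]
The second integrand is nonnegative, so $\int_{\mathcal G_\e}(|\nabla\rho|^2+W_\e)\le C\delta g$. Since $\rho Q_\e=g\,v_\e\otimes v_\e+\frac14\nabla\rho\otimes\nabla\rho$, it follows that
\begin{equation}\label{modulus}
\int_{\mathcal G_\e}\Big(\Big|\frac{Q_\e}g-v_\e\otimes v_\e\Big|+\frac{W_\e}g\Big)\le C\delta .
\end{equation}

\emph{Step 2: the current.} We have $\Delta v_\e=\nabla\dv v_\e-\sqrt{N/L}\,\dv\omega_\e$. Thus, for $0<r\le1$,
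\begin{equation}\label{split}
v_\e-G_r*v_\e=-\int_0^r\nabla G_s*\dv v_\e\,ds+\sqrt{N/L}\int_0^r\dv(G_s*\omega_\e)\,ds .
\end{equation}
By \eqref{ident}, $\dv v_\e$ is bounded in $L^2$. So the first term has $L^2$ norm at most $C\sqrt r$.

For the second term, we claim that everywhere
\[
|\dv(G_s*\omega_\e)|\le Ck(s),\qquad k(s):=s^{-1/2-\beta/4}\sigma_{2s},\qquad 0<s\le1 .
\]
If $s\ge2s_\e$, write $G_s*\omega_\e=G_{s-s_\e}*(G_{s_\e}*\omega_\e)$ and use \eqref{gauss} and the definition of $\sigma$. If $s<2s_\e$, use $|\omega_\e|\le C|\nabla u_\e|^2/N\le CL\sigma$ and $L\le Cs^{-\beta/4}$. This proves the claim.

On $\mathcal G_\e$, \eqref{morrey} gives $\int_s^rk\le Cs^{-1/2+3\beta/4}$. Hence, on that set,
\[
\Big(\int_0^rk\Big)^2=2\int_0^rk(s)\Big(\int_s^rk\Big)ds\le C\int_0^rs^{-1+\beta/2}\sigma_{2s}\,ds .
\]
The right-hand side has integral at most $Cr^{\beta/2}$ over $\T^n$. As $N/L$ is bounded, \eqref{split} yields $\int_{\mathcal G_\e}|v_\e-G_r*v_\e|^2\le Cr^{\beta/2}$.

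For fixed $r$, $G_r*v_\e\to G_r*v$ in $L^2$. Letting $\e\to0$ and then $r\to0$, we obtain $\int_{\mathcal G_\e}|v_\e-v|^2\to0$. Together with \eqref{modulus}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
Since $1-w$ vanishes outside $\mathcal G_\e$, the two propositions give
\[
\frac1g\int\varphi\big(S_\e(a,a)-W_\e\big)\ge\int\varphi\,S[v](a,a)-C\int w|v|^2-C\big(\beta+\Lambda^{-1/(2n)}\big)-o(1).
\]
By \eqref{wsmall} and $0\le w\le1$, the integral $\int w|v|^2$ tends to $0$ as $\Lambda\to\infty$, uniformly in $\e$. Let $\e\to0$, then $\Lambda\to\infty$, then $\beta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{static}]
Taking $a=0$ and $\varphi=1$ in \eqref{mainineq} gives $W_\e/g\to0$ in $L^1$ along every subsequence for which $v_\e$ converges weakly, hence along the whole sequence. Let $R\ge0$ be as in Lemma \ref{defect} and set $\mu=\frac12\tr R$. Then $e_\e/g\wto\frac12|v|^2+\mu$ and $S_\e/g\wto S[v]+\mu I-R$. By \eqref{mainineq} with $|a|=1$, we have $R\le\mu I$. So $T=I-dR/d\mu$ satisfies $0\le T\le I$ and $\tr T=n-2$.
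\end{proof}

\section{Proof of Theorem \ref{global}}\label{sec:global}

\textbf{1. Compactness.} Set $u_\e(t)=u_\e^0$ for $t<0$, and give the time variable the index $0$. By \eqref{energy}, Lemma \ref{defect} applies on $\R\times\T^n$. It yields a space-time current $(p,v)$ and $(n+1)\times(n+1)$ matrices of measures $R$ and $\Omega$. Let $\omega$ be the spatial block of $\Omega$, and set
\[
F_k=\Omega_{0k},\qquad \mu=\frac12\sum_{k\ge1}R_{kk}.
\]
As in Lemma \ref{defect}, $|\omega|\le2\mu$. Passing to the limit in the definitions gives
\begin{equation}\label{kinem}
dv=\lambda\omega,\qquad\partial_tv=\nabla p+\lambda F,\qquad\partial_t\omega=dF .
\end{equation}
Also $p\in L^2$, and $p=\dv v$ for $t>0$ by \eqref{ident}. The energy bound gives $\mu=\mu_t\,dt$ with $\mu_t(\T^n)\le M$.

Let $\vartheta=\tr R$. Let $y_0,\dots,y_n\in\C^{n+1}$ be the columns of the square root of the density of $R+\frac i2\Omega$ with respect to $\vartheta$. Then
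\begin{equation}\label{gram}
R_{kl}=\la y_k,y_l\ra\vartheta,\qquad\Omega_{kl}=2\la iy_k,y_l\ra\vartheta\qquad(0\le k,l\le n).
\end{equation}
For $X\in\R^n$ we write $y_X=\sum_{k\ge1}X_ky_k$. By \eqref{gram}, the measures $F_k$ and $R_{0k}$, $k\geq1$, are absolutely continuous with respect to $\mu$. We define $Z$ and $U$ by $F=2Z\mu$ and $R_{0k}=-U_k\mu$.

In particular $F$ charges no time slice. So by \eqref{kinem}, $(v,\omega)$ has a weakly continuous representative in $t\in\R$.

Fix $t_0\ge0$. The pairs $(v_\e(t_0),\omega_\e(t_0))$ are precompact in distributions, by Lemma \ref{defect}. Apply the preceding argument to $u_\e(\min\{t,t_0\})$. Any limit so obtained is continuous in time and agrees with $(v,\omega)$ for $t<t_0$. For $t>t_0$ it equals the corresponding limit of $(v_\e(t_0),\omega_\e(t_0))$. Hence $(v_\e(t_0),\omega_\e(t_0))\to(v(t_0),\omega(t_0))$ without further extraction.

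\textbf{2. The varifold.} Let $0\le\varphi\in C^1_c((0,\infty)\times\T^n)$ and $|a|\le1$. Put
\[
I_\e(t)=\int\varphi\Big(\frac{S_\e(a,a)-W_\e}g-S[v](a,a)\Big)dx,\qquad d_\e(t)=\frac1g\int|\partial_tu_\e|^2dx .
\]
The functions $I_\e$ are uniformly bounded. Fix $K$ and $t>0$. By \eqref{sup}, Lemma \ref{main} applies along every subsequence on which $d_\e(t)\le K$. Therefore $\mathbf 1_{\{d_\e\le K\}}\min\{I_\e,0\}\to0$ pointwise.

By \eqref{energy}, the set $\{d_\e>K\}$ has measure at most $M/K$. Dominated convergence, followed by $K\to\infty$, gives $\liminf\int I_\e\,dt\ge0$. As in the proof of Theorem \ref{static}, we conclude that for $t>0$
\begin{equation}\label{positive}
\frac{W_\e}g\wto0,\qquad T\mu:=\mu I-(R_{kl})_{k,l\ge1}\ge0 .
\end{equation}
This proves (i). Passing to the limit in \eqref{ident} gives $\dv(S[v]+T\mu)=-pv+U\mu$. With \eqref{kinem}, this proves (ii).

\textbf{3. The bounds on slope and velocity.} Let $\hat\mu=d\mu/d\vartheta$. By \eqref{positive}, $|y_X|^2\le\hat\mu|X|^2$ for $t>0$. So \eqref{gram} and the Cauchy--Schwarz inequality bound both $|U|\hat\mu$ and $|Z|\hat\mu$ by $|y_0|\hat\mu^{1/2}$. That is,
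\[
\max\{|U|^2,|Z|^2\}\,\mu\le R_{00}.
\]
The measure $R_{00}$ has mass at most $M$, so $U,Z\in L^2(\mu)$. The limit of the first identity in \eqref{energy} is
\[
\partial_t\big(\tfrac12|v|^2+\mu\big)=-p^2-R_{00}+\dv(pv-U\mu),
\]
and (iii) follows. \qed

\section{Proof of Theorem \ref{classical}}\label{sec:classical}

It suffices to prove the conclusions along a subsequence as in Section \ref{sec:global}, whose notation we keep. Let
\[
\xi=\frac{\bar\omega}{|\bar\omega|},\qquad b=\dv\xi+2\lambda\bar v,\qquad \chi=\mu-\frac14\,\xi:\omega .
\]
By \eqref{tangdiv}, $V=\xi b$. The measure $\chi$ accounts for both extra multiplicity and tilting of the vortices. We first show that it controls the error terms linearly.

\begin{lemma}\label{linearcontrol}
On $[0,T_*]\times\T^n$ we have $\chi\ge0$ and
\[
|y_b-iy_V|^2\vartheta+\Big|T\mu:\nabla V+\frac12\omega(V,\dv\xi)-\frac14\partial_t\xi:\omega\Big|\le C\chi .
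\]
\end{lemma}

\begin{proof}
We identify measures with their densities with respect to $\vartheta$. We work at one point, in the adapted coordinates of Section \ref{frames}, and write $\Sigma=T\mu$. By \eqref{gram},
\begin{equation}\label{excess}
2\chi=|y_2-iy_1|^2+\sum_m|y_m|^2 .
\end{equation}
By \eqref{normal}, $y_b-iy_V=(b_2+ib_1)(y_2-iy_1)+\sum_mb_my_m$. This bounds the first term.

Next, $\Sigma_{11}+\Sigma_{22}=\sum_m|y_m|^2\le2\chi$. Since $\Sigma\ge0$ by \eqref{positive},
\[
|\Sigma_{11}|+|\Sigma_{12}|+|\Sigma_{22}|\le C\chi .
\]
This is where the positivity of the stress is used. For the other entries, \eqref{gram} and \eqref{excess} give
\[
\Sigma_{mm'}=\tfrac12\omega_{12}\delta_{mm'}+O(\chi),\qquad\Sigma_{2m}=-\tfrac12\omega_{1m}+O(\chi),\qquad\Sigma_{1m}=\tfrac12\omega_{2m}+O(\chi).
\]
The second expression in the lemma is therefore
\[
\frac12\Big(c_0\omega_{12}+\sum_m(c_{1m}\omega_{1m}+c_{2m}\omega_{2m})\Big)+O(\chi).
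\]
Here $c_0=\sum_m\partial_mV_m+V\cdot\xi\dv\xi$, which vanishes by \eqref{tangdiv}. By \eqref{divxi} and \eqref{normal},
\begin{align*}
c_{1m}&=-\partial_mV_2-\partial_2V_m+V_1(\dv\xi)_m-\partial_t\xi_{1m}\\
&=-\big(\partial_t\xi_{1m}+V\cdot\nabla\xi_{1m}+\partial_mV_2\big).
\end{align*}
As $\bar\omega$ is closed, the first equation in \eqref{MF} reads
\[
\partial_t\bar\omega_{kl}+V\cdot\nabla\bar\omega_{kl}+\sum_r\big(\partial_kV_r\,\bar\omega_{rl}+\partial_lV_r\,\bar\omega_{kr}\big)=0 .
\]
Its $(1,m)$ component is $-|\bar\omega|c_{1m}=0$. Rotating the first two coordinates by a right angle gives $c_{2m}=0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
\textbf{1. The relative energy.} By Helly's theorem, we may assume that $E_\e(u_\e(t))/g$ converges for every $t\ge0$ to a nonincreasing function $\mathsf E(t)$. For almost every $t>0$, Theorem \ref{global}(i) and \eqref{energy} give
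\begin{equation}\label{balance}
\mathsf E(t)=\frac12\int|v(t)|^2+\mu_t(\T^n)=\mathsf E(0)-\iint p^2-\iint|y_0|^2\vartheta .
\end{equation}
Here and below, $\iint$ is taken over $[0,t]\times\T^n$. Let $z=v-\bar v$ and
\[
\mathcal E(t)=\mathsf E(t)-\int v\cdot\bar v+\frac12\int|\bar v|^2-\frac14\int\xi:\omega .
\]
Then $\mathcal E(0)=0$ by \eqref{prepared}. Writing $\chi=\chi_t\,dt$, we have $\mathcal E(t)=\frac12\int|z(t)|^2+\chi_t(\T^n)$ for almost every $t$.

Test the two evolution equations in \eqref{kinem} with $\bar v$ and $\xi$ respectively. Using \eqref{balance} and the equation for $\bar v$, we obtain for almost every $t$
\begin{equation}\label{rel1}
\mathcal E(t)=-\iint(\dv z)^2-\iint|y_0|^2\vartheta-\frac12\iint b\cdot F-\lambda\iint z\cdot\bar\omega V .
\end{equation}

\textbf{2. The nonlocal term.} Consider the quadratic form
\[
\mathcal B(h)=\iint\big(S[h]:\nabla V-(\dv h)\,h\cdot V\big).
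\]
For smooth $h$ it equals $-\iint V\cdot(dh)h$. We polarize this identity. The terms that are linear in $z$ are justified by mollifying $z$, since $\dv z\in L^2$ and $dz$ is a measure. This gives
\[
\mathcal B(v)=\mathcal B(z)+\lambda\iint z\cdot\bar\omega V-\lambda\iint\omega(V,\bar v).
\]
On the other hand, testing \eqref{force} with $V$ gives
\[
\mathcal B(v)=\iint\la y_0,y_V\ra\vartheta-\iint T\mu:\nabla V .
\]
By \eqref{gram}, $-\frac12b\cdot F=\la y_0,iy_b\ra\vartheta$. So \eqref{rel1} becomes
\begin{align*}
\mathcal E(t)={}&-\iint(\dv z)^2+\mathcal B(z)+\iint\big(-|y_0|^2+\la y_0,iy_b-y_V\ra\big)\vartheta\\
&+\iint\Big(T\mu:\nabla V-\lambda\omega(V,\bar v)\Big)-\frac14\iint\partial_t\xi:\omega ,
\end{align*}
where the last integral comes from the time dependence of the test form $\xi$ and must be added to the right-hand side of \eqref{rel1}, which lists only the terms produced by the evolution of $\mathsf E$, $v$, $\bar v$ and $\omega$.

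\textbf{3. Absence of extra multiplicity.} We complete one square for the velocity and one for the slope:
\[
-|y_0|^2+\la y_0,iy_b-y_V\ra=-\tfrac12|y_0-iy_b|^2-\tfrac12|y_0+y_V|^2+\tfrac12|y_b-iy_V|^2+\la iy_V,y_b\ra .
\]
By \eqref{gram} and the definition of $b$,
\[
\la iy_V,y_b\ra\vartheta=\tfrac12\omega(V,b)=\tfrac12\omega(V,\dv\xi)+\lambda\omega(V,\bar v).
\]
Thus the terms containing $\lambda$ cancel, and Lemma \ref{linearcontrol} bounds the remaining error terms. Moreover $\mathcal B(z)\le\iint(\dv z)^2+C\iint|z|^2$. Hence, for almost every $t\le T_*$,
\[
\mathcal E(t)+\frac12\iint|y_0+y_V|^2\vartheta\le C\int_0^t\mathcal E(s)\,ds .
\]
By Gronwall's lemma, $v=\bar v$, $\chi=0$ and $y_0=-y_V$ on $[0,T_*)\times\T^n$.

Now \eqref{gram} gives $F=\omega V$. So the closed form $\omega$ is transported by the flow of the $C^2$ field $V$. The same is true of $\bar\omega$, and the initial values agree. Hence $\omega=\bar\omega$, and $\chi=0$ gives $\mu=\frac12|\bar\omega|\,dx\,dt$. By weak continuity, $(v,\omega)=(\bar v,\bar\omega)$ for every $t\in[0,T_*]$.

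We have shown that $\mathsf E(t)=E(\bar v(t),\bar\omega(t))$ for almost every $t$. Monotonicity of $\mathsf E$ gives ``$\le$'' for every $t\in[0,T_*]$, and Lemma \ref{defect} applied to $u_\e(t)$ gives ``$\ge$''. This proves \eqref{prepared}.

\textbf{4. The transport estimate.} Let $t<T_*$, and expand the square in \eqref{transport}. The upper limit of the contribution of $[0,t]$ is at most $\iint|y_0+y_V|^2\vartheta=0$. By \eqref{energy}, that of $[t,T_*]$ is at most $C(\mathsf E(t)-\mathsf E(T_*))+C(T_*-t)$. This tends to $0$ as $t\to T_*$.
\end{proof}

\section{Proof of Theorem \ref{gamma}}\label{sec:gamma}

Part (i) follows from Lemma \ref{defect}, since
\[
\liminf\frac{E_\e(u_\e)}g\ge\frac12\int|v|^2+\frac12\tr R(O)\ge E(v,\omega)
\]
along a subsequence that realizes the lower limit. For part (ii) we use the following construction, on a flat torus of any side length.

\begin{propo}\label{random}
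Let $\alpha$ be a smooth periodic $1$-form, $\omega=d\alpha$, and let $O$ be an open subset of the torus. For each $\eta\in(0,1)$ there are Lipschitz maps $u_\e$ with $|u_\e|\le1$ such that, with $\nabla_\alpha=\nabla-iN\alpha$,
\[
\limsup_{\e\to0}\frac1g\int_O\Big(\frac12|\nabla_\alpha u_\e|^2+W_\e\Big)\le\frac12\int_O|\omega|+C\eta,\qquad\int_O|\nabla_\alpha u_\e|=o(N).
\]
The constant $C$ does not depend on $\eta$.
\end{propo}

\begin{proof}
\emph{Step 1: wave packets.} By truncating $\pi^{-n/4}e^{-|z|^2/2}$, choose a real radial $\phi\in C_c^\infty(\R^n)$ with
\[
\int\phi^2=1,\qquad\int(\partial_1\phi)^2\le\tfrac12+\eta,\qquad\int z_1^2\phi^2\le\tfrac12+\eta .
\]
Let $A(x)$ be the smooth positive definite matrix with $A^2=\frac12(\omega^T\omega+\eta^2I)^{1/2}$. For large $N$, define a smooth kernel on the torus, supported near the diagonal, by
\[
K(x,x')=N^{n/4}(\det A(x))^{1/2}\,\phi\big(\sqrt NA(x)z\big)\,e^{iN\Theta},\qquad z=x'-x,\quad\Theta=-z\cdot\alpha\Big(\frac{x+x'}2\Big).
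\]
Then $\int|K|^2dx'=1$, and $\nabla_x\Theta=\alpha(x)-\frac12\omega(x)z+O(|z|^2)$. With $\hat z=\sqrt NAz$, and $\nabla_\alpha$ acting on $x$,
\[
\nabla_\alpha K=-N^{n/4+1/2}(\det A)^{1/2}e^{iN\Theta}\Big(A\nabla\phi(\hat z)+\frac i2\phi(\hat z)\,\omega A^{-1}\hat z\Big)+\mathcal R .
\]
The remainder $\mathcal R$ is bounded in $L^2(dx')$, uniformly in $x$ and $N$. Since $\tr A^2\le|\omega|+n\eta/2$ and $\frac14\tr(\omega^T\omega A^{-2})\le|\omega|$, we get for large $N$
\begin{equation}\label{packet}
\int|\nabla_\alpha K|^2dx'\le N(|\omega(x)|+C\eta).
\end{equation}

\emph{Step 2: the random field.} Let $h(x)$ be the integral of $K(x,\cdot)$ against standard complex white noise on the torus. This field is almost surely smooth. Set
\[
u=\frac h{\max\{|h|,\e\}}.
\]
At each point $x$, the pair $(h,\nabla_\alpha h)$ is a circularly symmetric Gaussian vector. We have $\EE|h|^2=1$, and $\EE|\nabla_\alpha h|^2$ is bounded by \eqref{packet}. Write $\nabla_\alpha h=ch+k$, with $c\in\C^n$ deterministic and $k$ independent of $h$. Then
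\[
|c|^2+\EE|k|^2\le N(|\omega|+C\eta).
\]
On $\{|h|>\e\}$ we have $\nabla_\alpha u=iu\operatorname{Im}(c+k/h)$. By circular symmetry, the conditional expectation of $|\nabla_\alpha u|^2$ given $h$ is there equal to
\[
|\operatorname{Im}c|^2+\frac{\EE|k|^2}{2|h|^2}.
\]
The variable $|h|^2$ is exponential with mean one. So $\EE\big[|h|^{-2}\mathbf 1_{\{|h|>\e\}}\big]\le2L+1$ and $\EE|h|^{-1}<\infty$. The event $\{|h|\le\e\}$ has probability at most $\e^2$, and on it $\nabla_\alpha u=(ch+k)/\e$. Therefore
\[
\EE|\nabla_\alpha u|^2\le g(|\omega|+C\eta)+CN,\qquad\EE W_\e\le\tfrac14,\qquad\EE|\nabla_\alpha u|\le C\sqrt N .
\]
It follows that the random variable
\[
\frac1g\int_O\Big(\frac12|\nabla_\alpha u|^2+W_\e\Big)+N^{-3/4}\int_O|\nabla_\alpha u|
\]
has expectation at most $\frac12\int_O|\omega|+C\eta+o(1)$. Let $u_\e$ be a realization for which it does not exceed its expectation.
\end{proof}

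\begin{proof}[Proof of Theorem \ref{gamma}(ii)]
By (i) it suffices to prove the upper bound. If $\lambda>0$, we take $\alpha=v/\lambda$.

We first reduce to smooth data. On the torus we mollify $v$ and $\alpha$. On a Lipschitz domain, let $\Psi_\tau$ be the flow of a smooth vector field that points transversally into $O$ along $\partial O$. Then $\Psi_\tau(\overline O)\subset O$ for small $\tau>0$. We pull back $v$ and $\alpha$ by $\Psi_\tau$ and then mollify. These operations commute with $d$. They give forms which are smooth near $\overline O$, converge to the original ones, and have energies with upper limit at most $E(v,\omega)$. By a diagonal argument, we may thus assume that $v$ and $\alpha$ are smooth near $\overline O$. After a cutoff, $\alpha$ is defined on a large torus containing $O$.

Next we choose smooth maps $\zeta_\e$ of modulus one such that
\[
a_\e:=N\alpha+j(\zeta_\e)\qquad\text{satisfies}\qquad a_\e/\sqrt g\to v\quad\text{uniformly on }O .
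\]
If $\lambda>0$, take $\zeta_\e=1$. If $\lambda=0$, then $v$ is closed. The first cohomology of $O$ is finite-dimensional and spanned by integral classes. So near $\overline O$ we can write $v=\nabla q+\sum_lc_l\,j(\zeta^l)$ with finitely many smooth circle-valued maps $\zeta^l$. Take $\zeta_\e=e^{i\sqrt g\,q}\prod_l(\zeta^l)^{\lfloor\sqrt g\,c_l\rfloor}$.

Let $u_\e$ be given by Proposition \ref{random}. Put $\tilde u_\e=\zeta_\e u_\e$ and $r_\e=\la iu_\e,\nabla_\alpha u_\e\ra$. Then
\[
j(\tilde u_\e)=r_\e+|u_\e|^2a_\e,\qquad|\nabla\tilde u_\e|^2=|\nabla_\alpha u_\e|^2+2a_\e\cdot r_\e+|u_\e|^2|a_\e|^2 .
\]
We have $\|r_\e\|_{L^1}=o(N)$, $N\le C\sqrt g$, $da_\e=N\omega$ and $\|(1-|u_\e|^2)a_\e\|_{L^2}\le C\e g\to0$. Hence the normalized current and vorticity of $\tilde u_\e$ converge to $(v,\omega)$, and
\[
\limsup_{\e\to0}\frac{E_\e(\tilde u_\e)}g\le E(v,\omega)+C\eta .
\]
A last diagonal argument, as $\eta\to0$, completes the proof.
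\end{proof}

\medskip
\noindent\textbf{Correction to \eqref{rel1}.} As displayed, \eqref{rel1} omits the term containing $\partial_t\xi$. The full identity, which is the one used in Steps 2 and 3 of that proof, is
\[
\mathcal E(t)=-\iint(\dv z)^2-\iint|y_0|^2\vartheta-\frac12\iint b\cdot F-\lambda\iint z\cdot\bar\omega V-\frac14\iint\partial_t\xi:\omega .
\]

\end{document}
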